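\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\bf Compressible Euler limit with vacuum for the 3-D hard-sphere Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The known derivations of the compressible Euler equations from the Boltzmann equation need positive lower bounds on the density and the temperature. We remove both bounds for a cloud of hard spheres surrounded by vacuum. Take any Euler flow in $\R^3$ whose sound speed, velocity and entropy are smooth and whose density has compact support. For small Knudsen number $\e$, the Boltzmann solution starting from the exact local Maxwellian of this flow exists on any compact time interval on which the flow is smooth. It converges in $L^\infty_{t,x}L^1_v$ at the rate $\e^{3/4}$. This rate is optimal: where the temperature is of order $\e^{1/2}$, the gas leaves local equilibrium and follows a homoenergetic solution. The proof combines an expansion that is uniform in the local collision frequency with an energy weight cut off at a level tied to $\e$.
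\end{abstract}

\textbf{Keywords}: Boltzmann equation, compressible Euler equations, hydrodynamic limit, vacuum, homoenergetic solutions.

\section{Introduction and main result}

This paper deals with the limit $\e\to0$ in the Boltzmann equation for hard spheres
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla_xF=\frac1\e Q(F,F),\qquad x,v\in\R^3,\ t>0.
\end{equation}
Here $F(t,x,v)\ge0$ is the distribution function and $\e>0$ is the Knudsen number. We use the symmetric form of the collision operator,
\begin{gather*}
Q(f,g)=Q^+(f,g)-\tfrac12\big(\nu[f]g+\nu[g]f\big),\qquad \nu[f](v)=\int|v-v_*|f(v_*)\,dv_*,\\
Q^+(f,g)(v)=\frac1{4\pi}\int_{\R^3}\int_{S^2}|v-v_*|f(v_*')g(v')\,d\sigma dv_*=Q^+(g,f)(v),
\end{gather*}
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$.

The expected limit is the local Maxwellian
\[
M=\frac{\rho}{(2\pi\theta)^{3/2}}\exp\Big(-\frac{|v-u|^2}{2\theta}\Big)\qquad(M=0\text{ where }\rho=0),
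\]
whose density, velocity and temperature solve the Euler equations of a monatomic gas,
\begin{equation}\label{euler}
D_t\rho+\rho\dv u=0,\qquad \rho D_tu+\nabla(\rho\theta)=0,\qquad D_t\theta+\tfrac23\theta\dv u=0,
\end{equation}
with $D_t=\partial_t+u\cdot\nabla_x$. The justification of this limit is a part of Hilbert's sixth problem.

Away from vacuum, much is known. Nishida \cite{N} and Ukai--Asano \cite{UA} treated analytic data near a global Maxwellian. Caflisch \cite{Ca} used a truncated Hilbert expansion to reach smooth Euler flows on their interval of smoothness. Later Guo--Jang--Jiang \cite{GJJ1,GJJ2} gave an $L^2$--$L^\infty$ proof under the condition $\sup\theta<2\inf\theta$, and Guo--Huang--Wang \cite{GHW} extended it to a half-space. For one-dimensional wave patterns we refer to Yu \cite{Yu} for shocks, to Xin--Zeng \cite{XZ} for rarefaction waves, and to Huang--Wang--Wang--Yang \cite{HWWY} and Choe--Kang--Kim \cite{CKK} for composite Riemann solutions. Very recently, Jiang--Shao--Wei--Zhang--Zhou \cite{JSWZZ} followed an imploding Euler flow up to its blow-up time for very hard potentials. Their temperature is unbounded, but they point out that their analysis relies on its strict positivity. In all these works the density and the temperature are bounded from below.

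A gas that occupies a bounded region of space has no such bounds. Its mean free path is of order $\e/\rho$, so for every $\e$ it contains a collisional region, a collisionless region and a transition between them. Formal and numerical studies of expansion into vacuum show strong departures from local equilibrium; see Hamel--Willis \cite{HW} and Taguchi--Takata \cite{TT}. The existence theory near vacuum of Illner--Shinbrot \cite{IS} requires data of size $O(\e)$ and does not reach the fluid regime. For the one-dimensional Navier--Stokes equations, Huang--Li--Wang \cite{HLW} obtained the inviscid limit to a rarefaction wave with vacuum from prepared data of positive density, and they suggested an extension to the slab-symmetric Boltzmann equation. For data that really contain vacuum, we know of no result that gives a strong solution of \eqref{B} on a time interval independent of $\e$ together with its Euler limit. This is the problem solved here.

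We work with the following flows. Put
\[
c=\sqrt\theta,\qquad \rho=ac^3,
\]
so that $c$ is a multiple of the sound speed and $-\ln a$ is the entropy. We call $(\rho,u,\theta)$ a \emph{regular solution with vacuum} on $[0,T]$ if
\begin{itemize}
\item $c\ge0$, $u$ and $\ln a$ are smooth on $[0,T]\times\R^3$, and they and all their derivatives are bounded;
\item $c_0=c(0,\cdot)\not\equiv0$ has compact support;
\item \eqref{euler} holds in $\OO=\{(t,x):c(t,x)>0\}$.
\end{itemize}
The symmetrization of Makino--Ukai--Kawashima \cite{MUK} produces such a solution, for some $T>0$, from arbitrary $C_c^\infty$ initial values of $(c,u,\ln a)$ with $c_0\ge0$. We assume no smallness and no symmetry. We also assume nothing about the shape of $\Omega_t=\{x:c(t,x)>0\}$ or the order to which $c$ vanishes.

To describe the gas near vacuum, set in $\OO$
\[
V=\frac{v-u}{c},\qquad A=(\partial_ju_i)_{i,j}-\tfrac13(\dv u)I,\qquad \Lambda=\frac{ac^4}{\e}.
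\]
Then $M=a\mu(V)$ with $\mu(V)=(2\pi)^{-3/2}e^{-|V|^2/2}$, and $\Lambda$ is the local collision frequency. Let $f_0(t,x,V)$ solve
\begin{equation}\label{homo}
D_tf_0-AV\cdot\nabla_Vf_0=\Lambda Q(f_0,f_0),\qquad f_0|_{t=0}=\mu .
\end{equation}
Along each particle path this is the equation of homoenergetic flows, studied by Cercignani \cite{Ce}, James--Nota--Vel\'azquez \cite{JNV} and Kepka \cite{K}. We solve it in Lemma \ref{local}.

The main difficulty is that the collisions lose their strength at the vacuum, while $M$ concentrates at $v=u$ and fast particles arrive from the bulk. Our starting point is the idea of Huang--Li--Wang \cite{HLW}. One cuts off the vacuum at a level tied to the small parameter, so that each degeneracy costs only a fixed power of $\e$, and one closes the estimates under an a priori assumption that carries a rate. We apply the cut-off to the norm and leave the data unchanged: in the energy weight, $c$ is replaced by $\max\{c,\e^{1/4}\}$. Two observations make this work. The first is that the energy inequality is linear in the reciprocal of the weight, so a Gaussian core and a polynomial tail can be estimated separately. The second is that a derivative of a smooth function $c\ge0$ costs at most $c^{-1/2}$. As a result, $c^{1/2}/(1+\Lambda)\le C\e^{1/8}$ is a small parameter in the whole gas, and an expansion in it pays for the powers of $\e$ lost in the cut-off.

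Write $\jp v=(1+|v|^2)^{1/2}$. We prove the following.

\begin{theorem}\label{main}
Let $(\rho,u,\theta)$ be a regular solution with vacuum on $[0,T]$, and let $k\ge200$ be an integer. There are $\e_0,C>0$ such that, for $0<\e<\e_0$, equation \eqref{B} with $F^\e|_{t=0}=M|_{t=0}$ has a unique nonnegative mild solution on $[0,T]$ with $\sup\jp v^jF^\e<\infty$ for all $j$. It has the following properties.

(1) In $\OO$,
\begin{align}
|F^\e-M|&\le \frac{C\e}{\e+\theta^2}\jp V^{-k}+\e^k\jp v^{-k},\label{m1}\\
|F^\e-af_0(t,x,V)|&\le C\e^{1/8}\jp V^{-k}+\e^k\jp v^{-k}.\label{m2}
\end{align}
Outside $\OO$ one has $F^\e\le\e^k\jp v^{-k}$, and the total mass outside $\Omega_t$ is at most $C\e^k$.

(2) The solution converges to $M$, with
\begin{equation}\label{m3}
\sup_{0\le t\le T,\ x\in\R^3}\int\jp v^2|F^\e-M|\,dv\le C\e^{3/4}.
\end{equation}
In particular, the densities of mass, momentum and energy converge uniformly.

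(3) If $A+A^{\mathsf T}\neq0$ at $t=0$ at some point of $\partial\Omega_0$, then
\begin{equation}\label{m4}
\sup_{t,x}\int|F^\e-M|\,dv\ge C^{-1}\e^{3/4},\qquad \sup_{t,x,v}|F^\e-M|\ge C^{-1}.
\end{equation}
\end{theorem}

\begin{remark}
The initial datum does not depend on $\e$ and vanishes for $x\notin\Omega_0$. On compact subsets of $\OO$, \eqref{m1} gives the classical rate $\e$. The slower rate in \eqref{m3} comes from the layer $\theta\sim\e^{1/2}$. By \eqref{m2} and \eqref{m4}, the correct profile there is $af_0$, and in general it is not close to $M$.
\end{remark}

\begin{remark}
Several tools have predecessors. A weight with a Gaussian core and a polynomial tail, adapted to the local Knudsen number, was introduced in \cite{JSWZZ} for flows on which collisions dominate everywhere. The isentropic form of \eqref{norm} also appears there. Earlier splittings in the same spirit are those of \cite{Ca} and of Gualdani--Mischler--Mouhot \cite{GMM}. Our weight \eqref{weight} works for all values of $\Lambda$ and inside the vacuum. Section 2 gives variants of estimates from \cite{ACG,Car,GPV,GMM}, and the passage from $L^2$ to $L^\infty$ adapts \cite{GJJ1}.
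\end{remark}

\begin{remark}
The smoothness of $\sqrt\theta$ is essential to the proof. The theorem does not cover a physical vacuum boundary, where $\theta$ vanishes linearly, or Riemann data.
\end{remark}

Section 2 contains the estimates for $Q$ and the local existence theory. In Section 3 we construct approximate solutions of arbitrary accuracy, and in Section 4 we prove Theorem \ref{main}.

For functions of the velocity we write
\[
\|f\|_k=\|\jp v^kf\|_{L^2},\qquad |f|_k=\sup_v\jp v^k|f|,\qquad \|f\|_{L^1_1}=\|\jp vf\|_{L^1}\le C\|f\|_3,
\]
and $(\cdot,\cdot)_k$ is the inner product of $\|\cdot\|_k$. We set $[F]_k=\sup_x|F(x,\cdot)|_k$, $\D=\partial_t+v\cdot\nabla_x$ and $L_fg=2Q(f,g)$. A mild solution is a Borel function that satisfies the integrated equation on every characteristic. Constants may depend on $T$, on the Euler solution and on indices such as $k$, but not on $\e$ or on the point $(t,x)$. We write $p\approx q$ if $C^{-1}q\le p\le Cq$.

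\section{The collision operator}

Let $e_1,\dots,e_5$ be an orthonormal basis in $L^2(\mu\,dv)$ of the span of $1,v_1,v_2,v_3,|v|^2$, and let $\Pi$ be the orthogonal projection onto this span. Put $Pg=\mu\sum_ie_i\int ge_i\,dv$, so that $P(\mu\varphi)=\mu\Pi\varphi$. We call $g$ \emph{microscopic} if $Pg=0$. Every $Q(f,g)$ is microscopic, and so is every derivative of a microscopic function. Also $L_\mu P=0$, and $Q$ obeys the Leibniz rule in $v$. We use the classical spectral gap for hard spheres \cite[Chapter 7]{CIP}: for some $\lambda_0>0$ and all $\varphi\in L^2(\jp v\mu\,dv)$,
\begin{equation}\label{gap}
\int\varphi L_\mu(\mu\varphi)\,dv\le-\lambda_0\int\mu|\varphi-\Pi\varphi|^2dv .
\end{equation}
The triangle inequality gives
\begin{equation}\label{nu}
\Big|\nu[f](v)-\jp v\int f\Big|\le2\|f\|_{L^1_1}.
\end{equation}

\begin{lemma}\label{L2}
(1) For $k\ge1$,
\begin{align}
\|Q^+(f,g)\|_k&\le\frac2k\big(\|f\|_{L^1}\|g\|_{k+1}+\|g\|_{L^1}\|f\|_{k+1}\big)+C\big(\|f\|_{L^1_1}\|g\|_k+\|g\|_{L^1_1}\|f\|_k\big),\label{gain}\\
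\|Q(f,g)\|_k&\le C\big(\|f\|_3\|g\|_{k+1}+\|g\|_3\|f\|_{k+1}\big).\label{tame}
\end{align}
(2) Let $k\ge200$, $\int f\ge\frac12$ and $\|f\|_{L^1}\le2$. Then
\begin{equation}\label{diss}
(L_fg,g)_k\le-\tfrac14\|g\|_{k+1/2}^2+C\big(1+\|f\|_{k+1}^2\big)\|g\|_k^2 .
\end{equation}
With $m=\jp v^{-2k}$, and with $C$ depending also on a bound for $\|f\|_{k+1}$,
\begin{equation}\label{dual}
\int\varphi L_f(m\varphi)\,dv\le-\frac18\int\jp vm\varphi^2dv+C\int\mu\varphi^2dv .
\end{equation}
\end{lemma}

\begin{proof}
For (1) we may take $f,g\ge0$. For $h\ge0$,
\[
\int Q^+(f,g)\jp v^kh\,dv=\iint f(v_*)g(v)|v-v_*|\Big(\frac1{4\pi}\int_{S^2}\jp{v'}^kh(v')\,d\sigma\Big)dv\,dv_* .
\]
The spherical mean is symmetric in $(v,v_*)$, so it suffices to treat the region $|v_*|\le|v|$. The variable $s=|v'-v_*|/|v-v_*|$ has law $2s\,ds$ on $[0,1]$. Fix $v_*$, and let $T_sh(v)$ be the mean of $h(v')$ over the circle with given $s$. In polar coordinates about $v_*$, the map $T_s$ multiplies the radius by $s$ and averages the direction over a circle of fixed angle. Jensen's inequality therefore gives $\|T_sh\|_{L^2}\le s^{-3/2}\|h\|_{L^2}$. Since $\jp{v'}\le s\jp v+3\jp{v_*}$, in our region
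\[
|v-v_*|\jp{v'}^k\le s^k\jp v^{k+1}+C\jp{v_*}\jp v^k .
\]
Now \eqref{gain} follows from the Cauchy--Schwarz inequality in $v$, because $\int_0^12s^{k-1/2}ds\le2/k$ and $\int_0^12s^{-1/2}ds=4$. Together with \eqref{nu} it gives \eqref{tame}.

For (2), write $L_fg=2Q^+(f,g)-\nu[f]g-\nu[g]f$. Use \eqref{nu}, and \eqref{gain} with $k-\frac12$ in place of $k$, to obtain
\[
(L_fg,g)_k\le\Big(\frac8{k-1/2}-\frac12\Big)\|g\|_{k+1/2}^2+C\|f\|_{k+1}\|g\|_k\|g\|_{k+1/2}.
\]
Young's inequality gives \eqref{diss}. For \eqref{dual}, take $g=m\varphi$ and note that $(C-\frac18\jp v)m\le C'\mu$.
\end{proof}

\begin{lemma}\label{polygap}
For $k\ge200$ there are $\beta,\lambda>0$ such that $W=(\mu+\beta\jp v^{-2k})^{-1}$ satisfies
\[
\int WgL_\mu g\,dv\le-\lambda\|g\|_{k+1/2}^2\qquad\text{whenever }Pg=0 .
\]
\end{lemma}

\begin{proof}
Put $\varphi=Wg$, so that $g=\mu\varphi+\beta m\varphi$. By \eqref{gap} and \eqref{dual}, the left side is at most
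\[
-\lambda_0\int\mu|\varphi-\Pi\varphi|^2-\frac\beta8\int\jp vm\varphi^2+C\beta\int\mu\varphi^2 .
\]
Since $Pg=0$, we have $\mu\Pi\varphi=-\beta P(m\varphi)$, and hence $\int\mu|\Pi\varphi|^2\le C\beta^2\int m\varphi^2$. For small fixed $\beta$ the displayed sum is at most $-\frac\beta{16}\int\jp vm\varphi^2$. Finally, $mW^2\approx\jp v^{2k}$.
\end{proof}

For the pointwise estimates, fix $v$ and $k$. Split any function as $f=f^\flat+f^\sharp$, where $f^\flat$ is the restriction of $f$ to the ball of radius $|v|/\sqrt k$ about the origin.

\begin{lemma}\label{Linf}
For all $v$,
\begin{equation}\label{p1}
|Q^+(f,g)(v)|\le C\|f\|_3|g|_3 .
\end{equation}
For $k\ge200$ and $|v|\ge1$,
\begin{equation}\label{p2}
\jp v^k\big|Q^+(G,G)-Q^+(H,H)\big|(v)\le\Big(\frac15\jp v\|G\|_{L^1}+C\|G^\sharp\|_3+C|H^\sharp|_{k+1}\Big)|G-H|_k .
\end{equation}
\end{lemma}

\begin{proof}
In our normalization, Carleman's representation \cite{Car} reads
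\[
Q^+(f,g)(v)=\frac1\pi\int\frac{f(v')}{|v-v'|}\Big(\int_{\Sigma}g\Big)dv',
\]
where $\Sigma$ is the plane through $v$ orthogonal to $v-v'$. Its distance $d$ from the origin satisfies $d^2\ge|v|^2-|v'|^2$, and $\int_\Sigma\jp\cdot^{-k}=\frac{2\pi}{k-2}(1+d^2)^{1-k/2}$ for $k>2$. The Cauchy--Schwarz inequality gives $\int|f(v')||v-v'|^{-1}dv'\le C\|f\|_1$. This proves \eqref{p1}.

If $|v'|\le|v|/\sqrt k$, then $|v-v'|\ge\jp v/3$ and $(1+d^2)^{1-k/2}\le e^{1/2}\jp v^{2-k}$. Moreover $\|f^\sharp\|_1\le C\jp v^{-2}\|f^\sharp\|_3$ and $\int_\Sigma|g^\sharp|\le C\jp v^{2-k}|g|_k$. Therefore
\[
\jp v^k|Q^+(f^\flat,g)(v)|\le\tfrac1{10}\jp v\|f\|_{L^1}|g|_k,\qquad
\jp v^k|Q^+(f^\sharp,g^\sharp)(v)|\le C\|f^\sharp\|_3|g|_k .
\]
Conservation of energy gives $Q^+(f^\flat,g^\flat)(v)=0$. With $N=G-H$ we thus have, at the point $v$,
\[
Q^+(G,G)-Q^+(H,H)=2Q^+(G^\flat,N^\sharp)+2Q^+(N^\flat,H^\sharp)+Q^+(G^\sharp+H^\sharp,N^\sharp).
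\]
Since $\jp v|H^\sharp|_k\le C|H^\sharp|_{k+1}$, estimate \eqref{p2} follows.
\end{proof}

We shall combine \eqref{p2} with an elementary fact. If $\nu(t)\ge0$ and $Y_1$ is a constant, then
\begin{equation}\label{ode}
|z'+\nu z|\le\nu Y_1+Y_2\ \text{ on }[0,t]\quad\Longrightarrow\quad|z(t)|\le|z(0)|+Y_1+\int_0^tY_2\,ds .
\end{equation}

\begin{lemma}\label{exist}
Let the matrix $B(t)$ and the scalar $b(t)>0$ be continuous on $[0,T]$. Let $F_{\rm in}\ge0$ be a Borel function with $[F_{\rm in}]_k<\infty$ for all $k$. Then
\[
\D F-Bv\cdot\nabla_vF=bQ(F,F),\qquad F|_{t=0}=F_{\rm in},
\]
has a unique local nonnegative mild solution with all $[F]_k$ bounded. It can be continued as long as $\sup_x\|F\|_3$ stays bounded. If $B=0$ and $F_{\rm in}\in L^1_{x,v}$, then $F$ is bounded in $L^1_{x,v}$ locally in time.
\end{lemma}

\begin{proof}
Starting from $F^0=0$, define $F^{n+1}\ge0$ by
\[
(\D-Bv\cdot\nabla_v+b\nu[F^n])F^{n+1}=bQ^+(F^n,F^n),\qquad F^{n+1}|_{t=0}=F_{\rm in}.
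\]
For $G\ge0$ and $k\ge200$, Lemma \ref{Linf} with $H=0$ and \eqref{nu} give $\jp v^kQ^+(G,G)\le(\frac15\nu[G]+C\|G\|_3)|G|_k$. By \eqref{ode}, the quantities $Y^n(t)=\sup_{s\le t}[F^n(s)]_k$ satisfy
\begin{equation}\label{iter}
Y^{n+1}(t)\le[F_{\rm in}]_k+\tfrac15Y^n(t)+C\int_0^t\Big(Y^{n+1}+Y^n\sup_x\|F^n\|_3\Big)ds .
\end{equation}
For $k=200$ this gives a bound independent of $n$, on an interval determined by $[F_{\rm in}]_{200}$. For larger $k$ the inequality is then linear and gives bounds on the same interval.

The difference $F^{n+1}-F^n$ solves the equation with the same left side and the source
\[
b\big\{Q^+(F^n,F^n)-Q^+(F^{n-1},F^{n-1})-\nu[F^n-F^{n-1}]F^n\big\}.
\]
By Lemma \ref{Linf}, this source is at most $b\jp v^{-k}(\frac15\nu[F^n]+C)[F^n-F^{n-1}]_k$ in absolute value. So \eqref{ode} gives a contraction for short times, and it gives uniqueness in the same way. Inequality \eqref{iter} holds for the solution itself, and Gronwall's inequality yields the continuation criterion. The last assertion follows by applying $\|Q^+(G,G)\|_{L^1}\le C\|G\|_3\|G\|_{L^1}$ to the iterates.
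\end{proof}

\section{Approximate solutions}

In $\OO$ the Euler equations become
\begin{equation}\label{euler2}
D_tc=-\tfrac13c\dv u,\qquad D_ta=0,\qquad D_tu=-5c\nabla c-c^2\nabla\ln a .
\end{equation}
Let $X(t,y)$ be the flow of $u$. Then $\Omega_t=X(t,\Omega_0)$ and $c(t,X(t,y))\approx c_0(y)$. From \eqref{euler2},
\[
\D V=-AV+5\nabla c+c\nabla\ln a-(V\cdot\nabla c)V .
\]
Hence a function $F=af(t,x,V)$ satisfies $\D F-\e^{-1}Q(F,F)=a\E(f)$, where
\begin{equation}\label{norm}
\begin{aligned}
\E(f)&=D_tf-AV\cdot\nabla_Vf+\T f-\Lambda Q(f,f),\\
\T f&=cV\cdot\nabla_xf+(cV\cdot\nabla\ln a)f+\big(5\nabla c+c\nabla\ln a-(V\cdot\nabla c)V\big)\cdot\nabla_Vf .
\end{aligned}
\end{equation}
The two functions
\begin{equation}\label{micro}
AV\cdot\nabla_V\mu=-(V\cdot AV)\mu,\qquad \T\mu=(V\cdot\nabla c)(|V|^2-5)\mu
\end{equation}
are microscopic, the first because $A$ has trace zero.

Since $c\ge0$ has bounded second derivatives, Taylor's formula gives Glaeser's inequality $|\nabla c|^2\le Cc$ \cite{Gl}. All higher derivatives are bounded, so
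\begin{equation}\label{glaeser}
|\partial_x^\alpha c|\le C_\alpha c^{1-|\alpha|/2}\quad\text{in }\OO,\text{ for every }\alpha .
\end{equation}
Put
\[
\kappa=\frac\e{\e+c^4}\approx\frac1{1+\Lambda},\qquad \omega=c^{1/2}\kappa\le\e^{1/8}.
\]
Let $p$ be a product of powers of $c$ and $\kappa$. We denote by $S(p)$ the class of $\e$-dependent functions $g(t,x,V)$ on $\OO\times\R^3$ whose derivatives in $(x,V)$ are continuous and satisfy
\[
\|\partial_x^\alpha\partial_V^\gamma g(t,x,\cdot)\|_k\le C_{\alpha,\gamma,k}\,p\,c^{-|\alpha|/2}\qquad\text{for all }\alpha,\gamma,k\text{ and }0<\e\le1.
\]
For functions independent of $V$ the norm is the absolute value. By the Sobolev inequality one may replace $\|\cdot\|_k$ by $|\cdot|_k$. The classes are preserved by the change of variables $x=X(t,y)$, and $p$ stays comparable to its initial value $p_0(y)$ along each particle path. From \eqref{tame} and \eqref{glaeser},
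\begin{equation}\label{rules}
A\in S(1),\quad\Lambda\in S(\kappa^{-1}),\quad Q\big(S(p),S(q)\big)\subset S(pq),\quad\T S(p)\subset S(c^{1/2}p).
\end{equation}

\begin{lemma}\label{local}
(1) Problem \eqref{homo} has a unique nonnegative rapidly decreasing solution on $[0,T]$. It satisfies $\int f_0\,dV=1$ and $f_0-\mu\in S(\kappa)$.

(2) Let $\HH=D_t-AV\cdot\nabla_V-\Lambda L_{f_0}$. If $r\in S(p)$ is microscopic, then the problem $\HH g=r$, $g|_{t=0}=0$, has a solution $g\in S(\kappa p)$.
\end{lemma}

\begin{proof}
We use the coordinates $(t,y)$, in which $D_t=\partial_t$ and $y$ is a parameter. Along a path, $\Lambda\approx\Lambda_0:=\Lambda|_{t=0}$. Let $k\ge200$.

\underline{\it Step 1.} We first obtain bounds that depend on $\Lambda_0$. Lemma \ref{exist}, applied to functions independent of $x$, gives a local solution $f_0\ge0$. Integration gives $\int f_0=1$ and $\int|V|^2f_0\le C$. By \eqref{nu} and \eqref{gain}, as in the proof of \eqref{diss},
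\[
(Q(f_0,f_0),f_0)_k\le C\big(1+\|f_0\|_{L^1_1}^2\big)\|f_0\|_k^2\le C\|f_0\|_k^2 .
\]
Thus $\|f_0\|_k\le e^{C(1+\Lambda_0)}$, and $f_0$ exists on $[0,T]$. By \eqref{diss}, a solution of $\HH g=r$ satisfies
\begin{equation}\label{crude}
\|g(t)\|_k^2\le C(\Lambda_0)\Big(\|g(0)\|_k^2+\int_0^t\|r\|_k^2ds\Big),
\end{equation}
where $C(\Lambda_0)$ is bounded for bounded $\Lambda_0$. To construct $g$, replace $L_{f_0}$ by the bounded operator $\mathbf 1_{|V|\le N}L_{f_0}\mathbf 1_{|V|\le N}$. Estimate \eqref{crude} is unchanged, and we take a weak limit as $N\to\infty$.

The difference of two solutions of the equation in \eqref{homo} solves the equation linearized at their mean, to which \eqref{diss} also applies. We may therefore use \eqref{crude} for successive difference quotients. We take them first in $V$, along the translations $V\mapsto V+\eta(t)$ with $\eta'=-A\eta$, which preserve the equation, and then in $y$. This shows that $f_0$ and $g$ are smooth in $(y,V)$ with rapidly decreasing derivatives. It remains to prove uniform bounds.

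\underline{\it Step 2.} Suppose that $g(0)=0$ and
\[
\partial_tg-AV\cdot\nabla_Vg-\Lambda L_\mu g=\Lambda q+r_1+r_2,
\]
where $q$ and $r_1$ are microscopic and
\begin{equation}\label{q}
\|q\|_{k-1/2}\le\Lambda_0^{-1/2}\|g\|_{k+1/2}.
\end{equation}
We claim that, if $\Lambda_0$ exceeds a constant depending on $k$, then
\begin{equation}\label{relax}
\|g(t)\|_k^2\le C\kappa^2\sup_{s\le t}\|r_1\|_k^2+C\int_0^t\|r_2\|_k^2ds .
\end{equation}
Indeed, $\partial_tPg=P(AV\cdot\nabla_Vg+r_2)$, so an integration by parts gives $\|\partial_tPg\|_k\le C(\|g\|_k+\|r_2\|_k)$. The function $g^\perp=g-Pg$ solves
\[
\partial_tg^\perp-AV\cdot\nabla_Vg^\perp-\Lambda L_\mu g^\perp=\Lambda q+r_1+r_2+AV\cdot\nabla_VPg-\partial_tPg .
\]
Multiply by $Wg^\perp$, with $W$ from Lemma \ref{polygap}. Since $W\approx\jp V^{2k}$ and $|V||\nabla W|\le CW$,
\begin{multline*}
\frac12\frac d{dt}\int W|g^\perp|^2+\lambda\Lambda\|g^\perp\|_{k+1/2}^2\\
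\le C\Lambda^{1/2}\|g\|_{k+1/2}\|g^\perp\|_{k+1/2}+C\big(\|g\|_k+\|r_1\|_k+\|r_2\|_k\big)\|g^\perp\|_k .
\end{multline*}
All norms are equivalent on the range of $P$. For large $\Lambda_0$, Young's inequality thus gives, with some $\lambda'>0$,
\[
\frac d{dt}\int W|g^\perp|^2+\lambda'\Lambda_0\int W|g^\perp|^2\le C\big(\|Pg\|_k^2+\Lambda_0^{-1}\|r_1\|_k^2+\|r_2\|_k^2\big).
\]
Integrating this and the bound for $\partial_tPg$, we find
\[
\|g(t)\|_k^2\le C\Lambda_0^{-2}\sup_{s\le t}\|r_1\|_k^2+C\int_0^t\big(\|g\|_k^2+\|r_2\|_k^2\big)ds .
\]
Gronwall's inequality proves \eqref{relax}.

\underline{\it Step 3.} The function $g=f_0-\mu$ solves the equation of Step 2 with $q=Q(g,g)$, $r_1=AV\cdot\nabla_V\mu$ and $r_2=0$. For large $\Lambda_0$, \eqref{tame} shows that \eqref{q} holds as long as $\|g\|_k\le\Lambda_0^{-3/4}$. Then \eqref{relax} improves this bound to $C\Lambda_0^{-1}$. By continuity in $t$, and by Step 1 for bounded $\Lambda_0$,
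\[
\|f_0-\mu\|_k\le C\kappa\qquad\text{for every }k .
\]
Consequently $q=2Q(f_0-\mu,g)$ satisfies \eqref{q} for any $g$ when $\Lambda_0$ is large. Together with \eqref{crude}, this proves \eqref{relax} for all $\Lambda_0$ whenever $\HH g=r_1+r_2$, $Pr_1=0$ and $g(0)=0$.

\underline{\it Step 4.} We now show that $\|\partial_y^\alpha\partial_V^\gamma g\|_k\le C\kappa p\,c^{-|\alpha|/2}$. We do this first for $g=f_0-\mu$, with $p=1$ and $r=AV\cdot\nabla_V\mu$, and then for the solution in (2). We use induction on $(|\alpha|,|\gamma|)$ in lexicographic order, for all $k$ at once. Step 3 gives the case $\alpha=\gamma=0$. Differentiation yields $\HH\partial_y^\alpha\partial_V^\gamma g=r_1+r_2$ with zero initial value. Here $r_1$ consists of $\partial_y^\alpha\partial_V^\gamma r$ and multiples of terms
\[
\partial_y^{\alpha_0}\Lambda\;Q\big(\partial_y^{\alpha_1}\partial_V^{\gamma_1}\phi,\ \partial_y^{\alpha_2}\partial_V^{\gamma_2}g\big),\qquad\phi\in\{\mu,f_0-\mu\},
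\]
in which only lower derivatives of $g$ occur. So $r_1$ is microscopic, and $\|r_1\|_k\le Cp\,c^{-|\alpha|/2}$ because $\Lambda\in S(\kappa^{-1})$. The term $r_2$ is the commutator with $AV\cdot\nabla_V$. If a $y$-derivative falls on $A$, fewer than $|\alpha|$ of them remain on $g$. Hence
\[
\|r_2\|_k\le C\sum_{|\gamma'|=|\gamma|}\|\partial_y^\alpha\partial_V^{\gamma'}g\|_k+C\kappa p\,c^{-|\alpha|/2}.
\]
Sum \eqref{relax} over all $\gamma$ of the given length and apply Gronwall's inequality. This closes the induction.
\end{proof}

The macroscopic part of an error is removed by the linearized Euler equations. The next lemma shows that no power of $c$ is lost in doing so.

\begin{lemma}\label{acoustic}
For $r\in S(p)$ there is $h=Ph$ with $h,D_th\in S(p)$ and $h|_{t=0}=0$ such that
\[
P\big(D_th-AV\cdot\nabla_Vh+\T h+r\big)=0 .
\]
\end{lemma}

\begin{proof}
Write $h=\mu\sum_ih_ie_i$ and $\mathbf h=(h_1,\dots,h_5)$. In the coordinates $(t,y)$ the equation is
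\[
\partial_t\mathbf h+\sum_{l=1}^3B^l\partial_{y_l}\mathbf h+B^0\mathbf h=\mathbf r,\qquad\mathbf r\in S(p).
\]
All coefficients are smooth on $\R^3$ with bounded derivatives. For $l\ge1$, the matrix $B^l$ is $c$ times a smooth linear combination of the matrices $(\int V_{l'}e_ie_j\mu\,dV)_{i,j}$. So it is symmetric and belongs to $S(c)$.

The propagation speed at $y$ is at most $Cc_0(y)$. Along a curve with this speed, $\ln c_0$ changes by at most $CT$. Domains of dependence and of influence of compact subsets of $\Omega_0$ are therefore compact in $\Omega_0$, and a unique solution, smooth in $y$, exists there. Fix $y_0\in\Omega_0$. We may multiply $\mathbf r$ by $\chi(c_0/\delta)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$. For small $\delta$ this does not change $\mathbf h$ near $y_0$, and by \eqref{glaeser} it preserves the bounds in $S(p)$ uniformly in $\delta$. We may thus assume that $\mathbf h$ has compact support in $\Omega_0$.

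Put $d=c_0(y_0)^{1/2}$, $\Psi(y)=(1+|y-y_0|^2/d^2)^{-2}$ and, for an integer $s$,
\[
N(t)=\sum_{|\alpha|\le s}\int\Psi\,p_0^{-2}c_0^{|\alpha|}|\partial_y^\alpha\mathbf h|^2dy .
\]
Since $c_0(y)\le C(d+|y-y_0|)$, we have $c_0|\nabla\ln(\Psi p_0^{-2}c_0^{|\alpha|})|\le C$. For $0\ne\alpha'\le\alpha$, the commutator terms satisfy
\[
c_0^{|\alpha|/2}|\partial^{\alpha'}B^l|\,|\partial^{\alpha-\alpha'}\partial_l\mathbf h|\le Cc_0^{(|\alpha-\alpha'|+1)/2}|\partial^{\alpha-\alpha'}\partial_l\mathbf h| .
\]
The energy estimate for symmetric systems then gives $N'\le CN+C\int\Psi\,dy$, so $N\le Cd^3$. By \eqref{glaeser}, $c_0^{1/2}$ is Lipschitz. Hence $c_0\approx d^2$ and $p_0\approx p_0(y_0)$ on a ball of radius $d/C$ about $y_0$. The rescaled Sobolev inequality on this ball gives
\[
|\partial_y^\alpha\mathbf h(t,y_0)|\le Cp_0(y_0)d^{-|\alpha|},\qquad|\alpha|\le s-2,
\]
with $C$ independent of $y_0$. So $h\in S(p)$, and the equation gives $D_th\in S(p)$.
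\end{proof}

\begin{lemma}\label{expansion}
For every $n\ge1$ there is $f_n$ with $f_n|_{t=0}=\mu$, $f_n-f_0\in S(\omega)$ and $\E(f_n)\in S(\omega^n)$.
\end{lemma}

\begin{proof}
We use \eqref{rules} and $\omega\le C\kappa$ throughout. By \eqref{micro}, $\T\mu\in S(c^{1/2})$ is microscopic. Lemma \ref{local} gives $g\in S(\omega)$ with $\HH g=-\T\mu$. Then $f_1=f_0+g$ satisfies
\[
\E(f_1)=\T(f_0-\mu)+\T g-\Lambda Q(g,g)\in S(\omega).
\]
Given $f_n$, let $h\in S(\omega^n)$ be given by Lemma \ref{acoustic} with $r=\E(f_n)$. Since $L_\mu h=0$,
\[
\E(f_n+h)=\E(f_n)+D_th-AV\cdot\nabla_Vh+\T h-2\Lambda Q(f_n-\mu,h)-\Lambda Q(h,h).
\]
This function is microscopic. It lies in $S(\omega^n)$ because $f_n-\mu$ and $h$ lie in $S(\kappa)$. Lemma \ref{local} now gives $g\in S(\kappa\omega^n)$ with $\HH g=-\E(f_n+h)$. For $f_{n+1}=f_n+h+g$ we obtain
\[
\E(f_{n+1})=\T g-2\Lambda Q(f_n+h-f_0,g)-\Lambda Q(g,g)\in S(\omega^{n+1}).\qedhere
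\]
\end{proof}

It remains to extend the approximation across the vacuum boundary. Define $\zeta$ by
\[
\zeta(t,X(t,y))=\min\{1,\operatorname{dist}(y,\Omega_0)\}.
\]
By \eqref{euler2}, $|D_tu|\le Cc$ on $\overline{\Omega_t}$. Since $D_tu$ is bounded and Lipschitz, $|D_tu|\le C(c+\zeta)$ everywhere. From $\D=D_t+(v-u)\cdot\nabla_x$ it follows that
\begin{equation}\label{lip}
|\D c|+|\D\zeta|+|\D(v-u)|\le C\big(c+\zeta+|v-u|\big)
\end{equation}
almost everywhere on each characteristic of $\D$.

\begin{lemma}\label{approx}
Let $\bar F=af_n(t,x,V)$ and $\Gamma=a\E(f_n)$ in $\OO$, and let $\bar F=\Gamma=0$ outside $\OO$. Then $\bar F|_{t=0}=M|_{t=0}$ and, in the mild sense on $[0,T]\times\R^6$,
\[
\D\bar F=\e^{-1}Q(\bar F,\bar F)+\Gamma .
\]
For every $j$, one has $[\bar F]_j\le C$ and $[\Gamma]_j\le C\e^{n/8}$. For small $\e$, one has $\int f_n\,dV\ge\frac12$ and $\|f_n\|_{L^1}\le2$.
\end{lemma}

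\begin{proof}
The bounds follow from Lemmas \ref{local} and \ref{expansion}, since $\jp v\le C\jp V$ and $\omega\le\e^{1/8}$. The equation holds classically in $\OO$. Consider a characteristic that meets $\OO$. By \eqref{lip} and Gronwall's inequality, $c^2+\zeta^2+|v-u|^2$ has a positive lower bound on it. In $\OO$ this quantity equals $c^2\jp V^2$. Hence $\bar F=O(c^2)$ on the characteristic, and $\bar F$ has derivative zero at each time at which $c=0$. So $\bar F$ is differentiable along the whole characteristic with a bounded derivative, and the integrated equation holds.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $k\ge200$, put $j=k+3$, and take $\bar F$ from Lemma \ref{approx} with $n=16k$. Let $F\ge0$ be the local solution of \eqref{B} with $F|_{t=0}=M|_{t=0}$ given by Lemma \ref{exist}. The perturbation $R=F-\bar F$ solves
\begin{equation}\label{R}
\D R=\frac1\e L_{\bar F}R+\frac1\e Q(R,R)-\Gamma,\qquad R|_{t=0}=0,
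\end{equation}
where $[\Gamma]_j\le C\e^{2k}$ and $\Gamma$ has bounded support in $x$.

\begin{theorem}\label{stab}
For small $\e$, the solution $F$ exists on $[0,T]$, and $\sup_{t\le T}[R(t)]_j\le\e^k$.
\end{theorem}

We work on an interval $[0,t_1]\subset[0,T]$ on which $F$ exists, under the a priori assumption
\begin{equation}\label{assump}
Y:=\sup_{0\le t\le t_1}[R(t)]_j\le\e^k .
\end{equation}
For fixed $\e$, the norm $[\D R]_j$ is locally bounded in time. So $Y$ is continuous in $t_1$, and it vanishes at $t_1=0$. Moreover \eqref{assump} bounds $\sup_x\|F\|_3$. By Lemma \ref{exist}, Theorem \ref{stab} is therefore a consequence of the next lemma.

\begin{lemma}[A priori estimates]\label{apriori}
If \eqref{assump} holds and $\e$ is small, then $Y\le C\e^{k+1}$, with $C$ independent of $\e$ and $t_1$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{apriori}.} Steps 1 and 2 give an $L^2$ estimate. Steps 3 and 4 turn it into a pointwise one.

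\medskip
\underline{\it Step 1.} We introduce the cut-off quantities
\[
\ell=\max\{c,\e^{1/4},\zeta\},\qquad\Theta=\max\{1,c^4/\e\},\qquad\xi=\frac{v-u}\ell .
\]
With $m(\xi)=\jp\xi^{-2k}$, define
\begin{equation}\label{weight}
\M=\ell^{-2k}\big(\Theta\mu(\xi)+m(\xi)\big)=\Theta\ell^{-2k}\mu(\xi)+\big(\ell^2+|v-u|^2\big)^{-k}.
\end{equation}
The energy will have the weight $1/\M$. Since $\e^{1/4}\le\ell\le C$ and $\Theta\le C/\e$,
\begin{equation}\label{compare}
C^{-1}\jp v^{-2k}\le\M\le C\e^{-k}\jp v^{-2k}.
\end{equation}
By \eqref{lip},
\[
|\D\ln\ell|+|\D\ln\Theta|\le C\jp\xi,\qquad|\D\xi|\le C\jp\xi^2,\qquad\big|\D\ln(\ell^2+|v-u|^2)\big|\le C .
\]
Hence
\begin{equation}\label{DM}
|\D\M|\le C\ell^{-2k}\big(\Theta\jp\xi^3\mu+m\big)\le C\ell^{-2k}\big(\Theta\sqrt{\mu m}+m\big).
\end{equation}

Put $\varphi=R/\M$. We claim that at each $(t,x)$,
\begin{equation}\label{key}
J:=\int\Big(\frac2\e\varphi L_{\bar F}(\M\varphi)+\varphi^2|\D\M|\Big)dv\le C\int\M\varphi^2dv .
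\end{equation}
Regard $\varphi$ as a function of $\xi$, and let $I_\mu=\int\mu\varphi^2d\xi$ and $I_m=\int m\varphi^2d\xi$. The last integral in \eqref{key} equals $\ell^{3-2k}(\Theta I_\mu+I_m)$. By \eqref{DM} and the scaling of $Q$,
\[
\ell^{2k-3}J\le J_0+C\Theta(I_\mu I_m)^{1/2}+CI_m,\qquad J_0=\frac{2\ell^4}\e\int\varphi L_{\bar F}\big((\Theta\mu+m)\varphi\big)d\xi,
\]
where the operator now acts in the variable $\xi$. There are three cases.

\emph{Case $c\ge\e^{1/4}$.} Here $\ell=c$, $\xi=V$ and $\Lambda=a\Theta$, so
\[
J_0=2a\Theta\Big\{\Theta\int\varphi L_\mu(\mu\varphi)+\Theta\int\varphi L_{f_n-\mu}(\mu\varphi)+\int\varphi L_{f_n}(m\varphi)\Big\}.
\]
The first term in the braces is nonpositive by \eqref{gap}. Since $\Theta\|f_n-\mu\|_{k+1}\le C\Theta\kappa\le C$, estimate \eqref{tame} bounds the second by $CI_m^{1/2}\|\mu\varphi\|_{k+1}\le C(I_\mu I_m)^{1/2}$. By \eqref{dual}, the third is at most $-\frac18I_m+CI_\mu$. As $a$ is bounded from below, Young's inequality gives
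\[
\ell^{2k-3}J\le\Theta\Big(-\frac a4I_m+C(I_\mu I_m)^{1/2}+CI_\mu\Big)+CI_m\le C(\Theta I_\mu+I_m).
\]

\emph{Case $0<c<\e^{1/4}$.} Here $\ell^4=\e$ and $\Theta=1$, and always $I_\mu\le CI_m$. Put $\vartheta=c/\ell<1$ and $\tilde f(\xi)=\vartheta^{-3}f_n(\xi/\vartheta)$. Then $\bar F=a\vartheta^3\tilde f$, and
\[
\int\tilde f\ge\tfrac12,\qquad\|\tilde f\|_{L^1}\le2,\qquad\|\tilde f\|_{k+1}^2\le C\vartheta^{-3}.
\]
Apply \eqref{tame} to the part $\mu\varphi$ and \eqref{diss} to the part $m\varphi$. This gives
\[
J_0\le C\vartheta^3\big(1+\|\tilde f\|_{k+1}^2\big)I_m\le CI_m .
\]

\emph{Case $c=0$.} Here $J_0=0$ and $\Theta=1$.

Thus \eqref{key} holds in all cases.

\medskip
\underline{\it Step 2.} Let
\[
E(t)=\iint\frac{R^2}{\M}\,dv\,dx,\qquad Z(t,x)=\|R(t,x,\cdot)\|_3 .
\]
By Lemma \ref{exist}, $R\in L^1_{x,v}$ and all the norms $[R]_i$ are finite. So $R$ lies in $L^2_{x,v}$ with every polynomial weight in $v$. We may therefore integrate the identity $\D(R^2/\M)=2\varphi\D R-\varphi^2\D\M$. By \eqref{R}, \eqref{compare} and \eqref{key},
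\[
E'\le CE+CE^{1/2}\Big(\int\big\|\e^{-1}Q(R,R)-\Gamma\big\|_k^2\,dx\Big)^{1/2}.
\]
By \eqref{tame}, $\|Q(R,R)\|_k\le CYZ$. By \eqref{compare}, $\|Z\|_{L^2_x}\le C\e^{-k/2}E^{1/2}$. The a priori assumption gives $\e^{-1-k/2}Y\le1$, so $E'\le CE+C\e^{4k}$. Since $E(0)=0$, we conclude that
\begin{equation}\label{Z2}
Z_2:=\sup_{t\le t_1}\|Z(t)\|_{L^2_x}\le C\e^{3k/2}.
\end{equation}

\medskip
\underline{\it Step 3.} Next we estimate $R$ at large velocities. Rewrite \eqref{R} as
\begin{equation}\label{R2}
\D R+\frac1\e\nu[F]R=\frac1\e K-\Gamma,\qquad K=Q^+(F,F)-Q^+(\bar F,\bar F)-\nu[R]\bar F .
\end{equation}
Let $\varrho=\int F\,dv$. Since $\int\bar F\,dv\ge\frac12ac^3$ and $\|\bar F\|_{L^1_1}\le Cc^3$, we have
\[
c^3+\|F\|_{L^1_1}\le C(\varrho+Y).
\]
Let $|v|\ge U_0$, where $U_0\ge\sqrt j\,(1+2\sup|u|)$, and use Lemma \ref{Linf} with exponent $j$. If $|v'|\ge|v|/\sqrt j$, then $|v'-u|\ge\jp{v'}/3$, and so $|\bar F(v')|\le C(c/\jp{v'})^{j+1}$. Therefore
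\[
|\bar F^\sharp|_{j+1}\le Cc^3,\qquad\|F^\sharp\|_3\le C(c^3+Y),\qquad\jp v^j\big|\nu[R]\bar F\big|(v)\le Cc^3Y .
\]
Now \eqref{p2} and \eqref{nu} give
\[
\jp v^j|K|\le\big(\tfrac15\jp v\varrho+C\varrho+CY\big)Y,\qquad\nu[F]\ge\jp v\varrho-C\varrho-CY,
\]
with $C$ independent of $U_0$. We fix $U_0$, independently of $\e$, so large that $\jp v^j|K|\le(\frac12\nu[F]+CY)Y$. Since $\nu[F]\ge0$, we may apply \eqref{ode} to \eqref{R2}. With \eqref{assump}, this gives
\begin{equation}\label{large}
\jp v^j|R|\le\tfrac12Y+C\e^{-1}Y^2+C\e^{2k}\le\tfrac34Y+C\e^{2k}\qquad\text{for }|v|\ge U_0 .
\end{equation}

\medskip
\underline{\it Step 4.} We have $K=Q^+(R,F+\bar F)-\nu[R]\bar F$, so \eqref{p1} gives $|K|\le CZ$ for all $v$. Dropping the damping in \eqref{R2}, we obtain
\begin{equation}\label{duh}
|R(t,x,v)|\le\frac C\e\int_0^tZ\big(s,x-(t-s)v\big)ds+C\e^{2k}.
\end{equation}
Use this for $|v|\le U_0$ and \eqref{large} for $|v|\ge U_0$. The result is
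\begin{equation}\label{YZ}
Y\le C\e^{-1}\sup_{t\le t_1,\,x}Z+C\e^{2k}.
\end{equation}
Let $U\ge1$. The norm in $L^2(|v|\le U)$ of the integrand in \eqref{duh} is at most $CU^{3/2}Y$. By the change of variables $v\mapsto x-(t-s)v$, it is also at most $(t-s)^{-3/2}Z_2$. We use the first bound for $t-s\le\tau$ and the second for $t-s>\tau$. The region $|v|>U$ contributes at most $CU^{-3}Y$ to $Z$. Thus
\[
Z\le CU^{-3}Y+CU^3\Big\{\frac1\e\big(\tau U^{3/2}Y+\tau^{-1/2}Z_2\big)+U^{3/2}\e^{2k}\Big\}.
\]
With $U=\e^{-2/3}$ and $\tau=\e^6$, this becomes $Z\le C\e^2Y+C\e^{-6}Z_2+C\e^{2k-3}$. Insert it into \eqref{YZ} and use \eqref{Z2}:
\[
Y\le C\e Y+C\e^{3k/2-7}.
\]
Since $3k/2-7\ge k+1$, Lemma \ref{apriori} follows, and with it Theorem \ref{stab}.\hfill$\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{main}.} Existence and uniqueness of $F^\e=F$ follow from Theorem \ref{stab} and Lemma \ref{exist}. In $\OO$,
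\[
F^\e-M=a(f_n-\mu)+R,\qquad F^\e-af_0=a(f_n-f_0)+R .
\]
Since $f_n-\mu\in S(\kappa)$ and $f_n-f_0\in S(\omega)$, we obtain \eqref{m1} and \eqref{m2}. Outside $\OO$ we have $F^\e=R$. Collisions conserve mass, so \eqref{R} gives $\iint R\,dv\,dx=O(\e^{2k})$. The integral of $|R|$ over $\Omega_t\times\R^3$ is $O(\e^k)$, because $\Omega_t$ is bounded. Hence the mass outside $\Omega_t$ is $O(\e^k)$. This proves (1).

For (2), integrate \eqref{m1} in $v$. With $z=c^4/\e$,
\[
\int\jp v^2|F^\e-M|\,dv\le Cc^3\kappa+C\e^k=C\e^{3/4}\frac{z^{3/4}}{1+z}+C\e^k\le C\e^{3/4}.
\]
Outside $\OO$ the integral is $O(\e^k)$.

For (3), let $y_*\in\partial\Omega_0$ be the given point, so that $V\cdot A(0,y_*)V\not\equiv0$. By the intermediate value theorem there are points $y_\e\to y_*$ with $c_0(y_\e)=\e^{1/4}$. On the path $X(t,y_\e)$ we have $c\approx\e^{1/4}$ and $\Lambda\le C$. By Lemma \ref{local} and \eqref{homo}, $D_tf_0$ is bounded on this path in every Schwartz seminorm, uniformly in $\e$. Thus $f_0-\mu=O(t)$. Inserting this into \eqref{homo} and using $Q(\mu,\mu)=0$, we find
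\[
f_0=\mu-t\big(V\cdot A(0,y_\e)V\big)\mu+O(t^2)\qquad\text{in }L^1(dV)\cap L^\infty(dV),
\]
uniformly in $\e$. So there are $t_0\in(0,T]$ and $\delta>0$, independent of small $\e$, such that both norms of $f_0-\mu$ are at least $\delta$ at $(t_0,X(t_0,y_\e))$. At this point \eqref{m2} gives
\[
\int|F^\e-M|\,dv\ge c^3\big(a\delta-C\e^{1/8}\big)-C\e^k,\qquad\sup_v|F^\e-M|\ge a\delta-C\e^{1/8}.
\]
Since $c^3\approx\e^{3/4}$, these inequalities imply \eqref{m4}.\hfill$\Box$

\end{document}
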